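# The geometric P=W conjecture for closed surfaces and all reductive groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a component of the twisted or untwisted character variety of a closed surface of genus at least two, for any connected complex reductive group. We prove that $X$ has a dlt log Calabi–Yau compactification and that the dual complex of every such compactification is a PL sphere. We also prove that near infinity the Hitchin map is homotopic to the natural map to this sphere.

## 1. Introduction

Let $\Sigma$ be a compact Riemann surface of genus $g\ge2$, let $G\ne1$ be a connected complex reductive group, and let $z\in Z(G)$. Throughout, $X$ is a connected component of
$$\Big\{(A_i,B_i)\in G^{2g}:\ \prod_i[A_i,B_i]=z\Big\}/\!/G,$$
and $d=\dim_{\mathbb C}X$. The nonabelian Hodge correspondence for $G/\langle z\rangle$, followed by the Hitchin map, gives a proper continuous map
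$$h:X\to\mathcal B=\bigoplus_iH^0(\Sigma,K_\Sigma^{m_i})\cong\mathbb R^d .$$
Using the scaling action with weights $m_i$, write $h=|h|\cdot\hat h$, where $\hat h$ takes values in the unit sphere $\mathbb S\subset\mathcal B$.

A *dlt log Calabi–Yau compactification* of $X$ is a projective dlt pair $(\bar X,D)$ with $D$ reduced, $\bar X\setminus D=X$ and $K_{\bar X}+D\sim_{\mathbb Q}0$. Its dual complex $\mathcal D(D)$ has one simplex for each *stratum*, that is, each component of an intersection $\bigcap_{i\in J}D_i$ of components of $D$.

Choose neighbourhoods $O_i\supset D_i$ such that each inclusion $\bigcap_JD_i\subset\bigcap_JO_i$ is bijective on connected components. Choose continuous functions $\lambda_i\ge0$ on $X$ that vanish outside $O_i$ and have positive sum off a compact set. Used as homogeneous barycentric coordinates, they define a map $\mathrm{ev}$ from a neighbourhood of infinity in $X$ to $\mathcal D(D)$. Near infinity its homotopy class is independent of the choices.

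Let $W$ be the Weyl group, $\mathfrak a$ the real span of the coroots, and $r=\dim\mathfrak a$.

**Theorem.**

**(a)** *$X$ has a dlt log Calabi–Yau compactification with $K_{\bar X}+D\sim0$.*

**(b)** *For every dlt log Calabi–Yau compactification, $\mathcal D(D)$ is PL homeomorphic to $S^{d-1}$. The cone over it is PL homeomorphic to*
$$\big((\mathfrak a\oplus\mathfrak a)/W\big)^{3g-3}\times\mathbb R^{\,d-(6g-6)r}.$$

**(c)** *For every such compactification there is a homeomorphism $\phi:\mathcal D(D)\to\mathbb S$ such that $\hat h$ and $\phi\circ\mathrm{ev}$ are homotopic on the complement of a compact subset of $X$.*

This is the geometric P=W conjecture of Katzarkov–Noll–Pandit–Simpson [KNPS] for closed surfaces, with the refinement of Mauri–Mazzon–Stevenson [MMS, Conjectures 1.3.1 and 4.2.7]. The homotopy in (c) is defined on $X$ itself, including its singular points.

### Previous results

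- Mauri, Mazzon and Stevenson [MMS] treated genus one for $GL_n$ and $SL_n$, and the group $\mathbb C^*$.
- For $SL_2$ and $g\ge2$, Ayilliath-Kutteri, Farajzadeh-Tehrani and Frohman [AFF] constructed a compactification with toric boundary components whose intersection complex is a sphere.
- Argüz and Bousseau [AB] proved that this compactification is log canonical and log Calabi–Yau. They deduced (a) for $SL_2$, and state (a) for general $G$ and $z=1$ as their Conjecture 1.1(i).
- A very recent preprint [R2] addresses the geometric P=W conjecture for rank two local systems. I have not seen its full text, and I claim no priority in that case.
- For *punctured* surfaces there are homotopy sphere theorems for generic monodromy [Si2, Su1]. There are also log Calabi–Yau compactifications for $SL_3$ [Kim], and for reductive groups with generic monodromy or in type $A$ with prescribed spectra [Su2].

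To my knowledge, all three parts of the theorem are new whenever $G$ has a simple factor of rank at least two. This includes the twisted and untwisted varieties for $GL_n$ and $SL_n$ with $n\ge3$. Parts (a) and (b) prove Conjecture 1.1 of [AFF] for $g\geq 2$. For $SL_2$, the cone in (b) is the Dehn–Thurston space $(\mathbb R^2/\pm)^{3g-3}$ used there.

### Method

Choosing eigenflags along a pants decomposition gives a Galois cover of $X$. This cover is birational to a torus, and the volume form becomes the Haar form (§3). Parts (a) and (b) follow (§4). The construction adapts the cutting and gluing of Fock–Goncharov [FG] and Simpson's use of Fenchel–Nielsen coordinates [Si2].

For (c), we show that $\hat h$ has small Dirichlet energy at infinity along algebraic curves (§5). Averaging, as in the work of Schoen–Uhlenbeck and Brezis–Nirenberg [BN], then deforms $\hat h$ to a map that factors through the dual complex (§6). The degree is computed in §7.

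## 2. Preliminaries

### The varieties

Let $H$ be the simply connected cover of $[G,G]$, and let $Z^0$ be the identity component of $Z(G)$. For $\zeta\in Z(H)$, define $R_\zeta\subset H^{2g}$ by $\prod[A_i,B_i]=\zeta$, and put $X_\zeta=R_\zeta/\!/H$.

The free quotients $R_\zeta/Z(H)^{2g}$ are the connected components of $\mathrm{Hom}(\pi_1\Sigma,G^{\rm ad})$ [Li], which has rational singularities [HSS]. Each $R_\zeta$ is itself connected, because $Z(H)^{2g}$ preserves the nonempty connected set of unitary solutions [AMM]. Lifting along $H\times Z^0\to G$ gives, for some $\zeta$,
$$X=\big(X_\zeta\times(Z^0)^{2g}\big)/\Lambda,\qquad\Lambda=\ker(H\times Z^0\to G)^{2g}.\tag{1}$$
So $X$ is irreducible, and it has rational singularities by Boutot's theorem.

Call a point *good* if the induced semisimple representation into $G^{\rm ad}$ has trivial centralizer. The good points form a smooth dense open set $X^{\rm good}$, over which the quotient (1) is free. Its complement has codimension at least two, because the strata by stabilizer type are symplectic and hence even-dimensional.

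### Skeleta

Let $\Omega\neq0$ be a rational top-degree form on a variety. For a prime divisor $F$ on a normal birational model, put $a_\Omega(F)=1+\mathrm{ord}_F\Omega$. Call $\Omega$ *logarithmic* if $a_\Omega(F)\ge0$ for all $F$. In that case let $\mathrm{Sk}(\Omega)$ be the closure, among real valuations of the function field, of
$$\{c\cdot\mathrm{ord}_F:\ c\ge0,\ a_\Omega(F)=0\}.$$
We use three standard facts (see [Ko, Chapter 2] and [MMS]).

- **(S1)** A Haar form on a torus $\mathbb T$ is logarithmic. Its skeleton is the space $\mathsf N(\mathbb T)=X_*(\mathbb T)\otimes\mathbb R$ of monomial valuations. For each nonzero rational function $f$, the function $v\mapsto v(f)$ is PL on $\mathsf N(\mathbb T)$.
- **(S2)** If $(\bar X,D)$ is projective and dlt with $\mathrm{div}\,\Omega=-D$, then $\mathrm{Sk}(\Omega)$ is the cone over $\mathcal D(D)$. The coordinates on the cone of a stratum are the values $v(z_i)$ on local equations of the $D_i$ containing it.
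- **(S3)** A generically finite pullback multiplies $a_\Omega$ by the ramification index. So for a generically Galois cover $\pi$, the form $\Omega$ is logarithmic if and only if $\pi^*\Omega$ is. In that case $\mathrm{Sk}(\Omega)$ is the quotient of $\mathrm{Sk}(\pi^*\Omega)$ by the Galois group.

## 3. A toric cover

Fix opposite Borel subgroups $B=UT$ and $B^-=NT$ of $H$, with simple root subgroups $x_i$ and $y_i$. Let $\rho$ be the half-sum of the positive roots, and put
$$\delta(t)=t^\rho\prod_{\alpha>0}(1-t^{-\alpha}).$$
Symbols such as $du$, $dn$, $dt$, $dM$ denote algebraic Haar forms. The sign $\doteq$ means equality up to a nonzero constant whose absolute value does not depend on $\zeta$.

Right-trivializing the differentials gives
$$dM\doteq t^{-2\rho}\,du\,dt\,dn\quad(M=utn),\qquad dM\doteq\eta^{-2\rho}\,dm\,d\eta\,dm'\quad(M=m\dot w_0\eta m'),\tag{2}$$
$$dM\doteq t^{-\rho}\delta(t)\,dn\,du\,dt\quad(M=n\,ut\,n^{-1}).\tag{3}$$
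Here $u\in U$, $\ t,\eta\in T$ and $n,m,m'\in N$. Exchanging $U$ and $N$ in (3) replaces $t^{-\rho}$ by $t^\rho$.

Fix a reduced word $w_0=s_{i_1}\cdots s_{i_l}$. Following Lusztig, put $u(a)=x_{i_1}(a_1)\cdots x_{i_l}(a_l)$ for $a\in(\mathbb C^*)^l$. The next lemma is well known.

**Lemma 1.** *We have $u(a)\in m(a)\dot w_0\eta(a)N$, where $m(a)\in N$, $\ \eta(a)=\prod_k\beta_k^\vee(a_k)^{-1}$, and $\beta_1,\dots,\beta_l$ are the positive roots. The map $a\mapsto u(a)$ is birational to $U$, and $\eta(a)^\rho\,du\doteq d\log a$.*

*Proof.* Use $x_i(b)=y_i(1/b)\,\dot s_i\,\alpha_i^\vee(1/b)\,y_i(1/b)$. By induction, the product of the first $k$ factors of $u(a)$ lies in
$$y_{i_1}(c_1)\dot s_{i_1}\cdots y_{i_k}(c_k)\dot s_{i_k}\,\eta_kN,$$
where
$$\eta_k=s_{i_k}(\eta_{k-1})\,\alpha_{i_k}^\vee(1/a_k),\qquad c_k=\eta_{k-1}^{-\alpha_{i_k}}/a_k+(\text{a function of }a_1,\dots,a_{k-1}).$$
This gives the formula for $\eta$. The $c_k$ are root coordinates of $m(a)$, so $a\mapsto m(a)$ is birational, and hence so is $a\mapsto u(a)$.

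Since $\eta_k^\rho/\eta_{k-1}^\rho=\eta_{k-1}^{-\alpha_{i_k}}/a_k$, the triangular Jacobian gives $dm\doteq\eta^\rho\,d\log a$. Comparing the two formulas in (2) gives $dm\doteq\eta^{2\rho}du$. ∎

### One pair of pants

Let $Q$ be the variety of $(k_j,t_j)_{j=1}^3\in(H\times T^{\rm reg})^3$ such that the elements $M_j=k_jt_jk_j^{-1}$ satisfy $M_1M_2M_3=1$, modulo left multiplication of the $k_j$ by $H$. The group $N_H(T)^3$ acts on $Q$ by changing the frames $k_j$.

Define a volume form $\nu$ on $Q$ as follows. Multiply $dM_1\,dM_2$ by the Haar form along the $T^3$-orbits, then divide by the Haar form of $H$ and by $\prod_j\delta(t_j)$. Up to sign, $\nu$ is invariant under $N_H(T)^3$ and under cyclic permutation of the indices.

**Lemma 2.** *$Q$ is birational to a torus $\mathbb T_Q$ on which $\nu$ is a Haar form. The map $(t_1,t_2,t_3):\mathbb T_Q\to T^3$ is a split surjective homomorphism, and $T^3$ acts by translations with finite kernel. The map $\mathbb T_Q\dashrightarrow Q$ is a morphism where all $t_j$ are regular.*

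*Proof.* On each component of $Q$, any two of the $M_j$ form a general pair in $H^2$. Since $H\times T$ is irreducible, any two of the $(k_j,t_j)$ are then in general position.

So we may generically write $k_3\in u_0B^-$ with $u_0\in U$. After conjugating by $u_0^{-1}$, we have $M_3=n_3t_3$ and $k_j\in n_jB$ for $j=1,2$, with all $n_j\in N$. Moreover
$$g_1:=M_1^{-1}=n_1u(a)t_1^{-1}n_1^{-1},\qquad g_2:=M_2=n_2u(a')t_2n_2^{-1}.\tag{4}$$
Write $g_j=m_j\dot w_0\eta_jm_j'$. Then
$$m_1=n_1m(a),\quad m_2=n_2m(a'),\quad\eta_1=\eta(a)t_1^{-1},\quad\eta_2=\eta(a')t_2 .$$
The condition $M_3=g_2^{-1}g_1\in B^-$ says exactly that $m_1=m_2=:m$, which determines $n_2$. Then $n_3=m_2'^{-1}t_3m_1't_3^{-1}$ and $t_3=\eta_1/\eta_2$, that is,
$$t_1t_2t_3=\eta(a)/\eta(a').\tag{5}$$

By (2) and (3),
$$dM_1\,dM_2\doteq t_3^\rho\delta(t_3)\,du_0\,dg_2\,dn_3\,dt_3\doteq\delta(t_3)(\eta_1\eta_2)^{-\rho}\,du_0\,dm\,d\eta_1\,dm_1'\,d\eta_2\,dm_2' .$$
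Computing $dg_1$ by both (2) and (3), and using Lemma 1, gives
$$\eta_1^{-\rho}\,dm\,d\eta_1\,dm_1'\doteq\delta(t_1)\,dm\,d\log a\,dt_1 .$$
The same holds for $g_2$. Therefore
$$dM_1\,dM_2\doteq\delta(t_1)\delta(t_2)\delta(t_3)\;du_0\,dn_1\;d\log a\;d\log a'\;dt_1\,dt_2 .$$

The factor $du_0\,dn_1$ is the invariant form on $H/T$. Use the action of $H$ to set $u_0=n_1=1$. The frames are then parametrized by $\tau\in T^3$, through $k_1\in U\tau_1$, $\ k_2\in n_2U\tau_2$ and $k_3\in N\tau_3$. Their unipotent factors are uniquely determined, and are regular functions of the parameters where the $t_j$ are regular.

The remaining group $T$ acts freely by translations on the torus with coordinates $(a,a',t_1,t_2,\tau)$. Let $\mathbb T_Q$ be the quotient. Split surjectivity follows from (5), because the coroots generate $X_*(T)$. The other assertions follow from the formulas above. ∎

Put $\mathbb T_P=\mathbb T_Q/T^3$. The group $W^3$ acts birationally on $\mathbb T_P$ and preserves its Haar form up to sign. So it acts on $\mathsf N(\mathbb T_P)$.

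**Lemma 3.** *The simple reflection $s_i$ in the $j$-th factor of $W^3$ fixes every $v\in\mathsf N(\mathbb T_P)$ with $v(t_j^{\alpha_i})=0$.*

*Proof.* The skeleton depends only on the volume form, so by cyclic symmetry we may take $j=2$. Write $t=t_2$. The reflection replaces $u(a')t$ by its $N$-conjugate in $Us_i(t)$. We compute this conjugate as in [BK].

The subgroup $y_i$ commutes with $x_k$ for $k\ne i$, and
$$y_i\Big(\frac1\xi\Big)x_i(b)=x_i\Big(\frac{b\xi}{\xi+b}\Big)\,\alpha_i^\vee\Big(\frac{\xi}{\xi+b}\Big)\,y_i\Big(\frac1{\xi+b}\Big).$$
Let $b_1,\dots,b_n$ be the $a'_k$ with $i_k=i$, in order, and put $\xi_p=\xi_0+b_1+\dots+b_p$. Then
$$y_i(1/\xi_0)\,u(a')\,t=u(a'')\,\alpha_i^\vee(\xi_0/\xi_n)\,t\;y_i(t^{\alpha_i}/\xi_n),$$
where each $a''_k/a'_k$ is a monomial in the ratios $\xi_p/\xi_{p'}$. The required conjugate is obtained when $\xi_n=t^{\alpha_i}\xi_0$, that is, when
$$(t^{\alpha_i}-1)\,\xi_p=t^{\alpha_i}(b_1+\dots+b_p)+b_{p+1}+\dots+b_n .$$

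Lift $v$ to a monomial valuation in $(a,a',t_1,t_2)$. As $v(t^{\alpha_i})=0$, the right side has valuation $\min_kv(b_k)$ for every $p$. So $v(a''_k)=v(a'_k)$. Thus the monomial valuations $s_iv$ and $v$ agree on all characters, and they are equal. ∎

### Gluing

Choose a pants decomposition of $\Sigma$ whose dual graph $(\mathsf V,\mathsf E)$ has no loops. For example, take a cycle of length $2g-2$ with every other edge doubled. Then $|\mathsf E|=3g-3$.

A point of $X_\zeta$ is given by a triple with $M_1M_2M_3=1$ at each vertex and an element $J_e\in H$ for each edge, modulo $H^{\mathsf V}$. They satisfy
$$J_eM_{e^+}J_e^{-1}M_{e^-}=\zeta_e .\tag{6}$$
Here $e^\pm$ are the two half-edges of $e$, and the $\zeta_e$ are fixed central elements, all but one of them trivial.

Divide $\prod_{\mathsf V}dM_1\,dM_2\prod_{\mathsf E}dJ_e$ by the Haar forms of the equations (6) and of $H^{\mathsf V}$. The result is the Reidemeister torsion form on $X_\zeta$. It is regular and nonvanishing on the good locus, where $H^0$ and $H^2$ of the adjoint local system vanish.

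Its product with a Haar form on $(Z^0)^{2g}$ descends to a form $\Omega$ on $X^{\rm good}$. By §2, $\Omega$ generates $K_X$. So $X$ is Gorenstein with rational singularities, and hence has canonical singularities.

Put $\mathcal W=W^{\mathsf E}$ and $\mathsf A=\mathfrak a^{\mathsf E}$.

**Proposition 4.** *There are a torus $\mathbb T$ and a generically Galois map $\pi:\mathbb T\dashrightarrow X$ with group $\mathcal W$ such that*
$$\pi^*\Omega=c\;d\log\chi_1\wedge\dots\wedge d\log\chi_d$$
*for a basis of characters $\chi_i$. For fixed $G$, the number $|c|\neq0$ is independent of $\zeta$. In particular, $\Omega$ is logarithmic.*

*Proof.* First take $X=X_\zeta$. Where all $M_{e^+}$ are regular semisimple, the choices of conjugates $t_{e^+}\in T$ form a $\mathcal W$-torsor $\tilde X$. Setting $J_e=k_{e^-}k_{e^+}^{-1}$ identifies $\tilde X$ generically with
$$\{x\in Q^{\mathsf V}:\ t_{e^+}t_{e^-}=\zeta_e\text{ for all }e\}/T^{\mathsf E}.$$
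By Lemma 2, these equations cut out in $\mathbb T_Q^{\mathsf V}$ a coset of a subtorus that does not depend on $\zeta$. Let $\mathbb T$ be the quotient of this coset by $T^{\mathsf E}$, with an origin chosen where all $t_{e^+}=1$.

The graph has no loops, so the coset projects onto each factor $\mathbb T_Q$. Hence $\mathbb T$ is birational to a component of $\tilde X$. It follows that a general point of the irreducible variety $X$ has general restriction to each pair of pants. All its lifts therefore lie in our charts, and $\mathbb T$ is birational to the whole of $\tilde X$.

To compute the form, write $J_e=k_{e^-}\exp(\xi)\,\tau\,k_{e^+}^{-1}$, with $\tau\in T$ and $\xi$ in the sum of the root spaces. At $\xi=0$, the differential of (6) is conjugate to
$$(1-\mathrm{Ad}\,t_{e^+})\,d\xi+d\log(t_{e^+}t_{e^-}).$$
Eliminating $\xi$ divides the form by $\delta(t_{e^+})^2=\pm\delta(t_{e^+})\delta(t_{e^-})$. These are exactly the denominators in the definition of $\nu$. So $\pi^*\Omega$ is, up to $\doteq$, the form $\prod_{\mathsf V}\nu$ divided by the Haar forms of the equations $t_{e^+}t_{e^-}=\zeta_e$ and of $T^{\mathsf E}$. This is a Haar form, with $|c|$ independent of $\zeta$.

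For general $X$, multiply by $(Z^0)^{2g}$ and use (1). The group $\Lambda$ multiplies the $M$'s and $J$'s by central elements. Its action lifts to translations of the torus that commute with $\mathcal W$, and we take the quotient torus. ∎

**Proposition 5.** *There is a positively homogeneous, $\mathcal W$-equivariant PL homeomorphism*
$$\mathsf A\oplus\mathsf A\oplus\mathbb R^{n}\to\mathsf N:=\mathsf N(\mathbb T),\qquad n=d-2\dim\mathsf A,$$
*where $\mathcal W$ acts linearly on each copy of $\mathsf A$ and trivially on $\mathbb R^n$.*

*Proof.* By (S1), $\mathcal W$ acts on $\mathsf N$ by homogeneous PL maps. The eigenvalues $t_{e^+}$ give a linear surjection $\ell:\mathsf N\to\mathsf A$. The twist action of $T^{\mathsf E}$ on the frames $k_{e^+}$ gives a linear injection $\iota:\mathsf A\to\ker\ell$. They have three properties.

1. $\ell(wv)=w\ell(v)$.
2. $w(v+\iota\tau)=wv+\iota(w\tau)$.
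3. If a simple reflection $s$ fixes $\ell(v)$, then $sv-v\in\iota\mathsf A$.

The first is clear. For the second, $\mathcal W$ normalizes the twist action. So the pullback of a character by $w$ is an eigenfunction for twisting, that is, a character times a rational function of twist-invariant characters.

For the third, note that $\iota\mathsf A$ is the kernel of the projection
$$\mathsf N\to\mathsf N(\mathbb T_P)^{\mathsf V}\times\mathsf N\big((Z^0)^{2g}\big).$$
Each component of this projection is restriction of valuations along a dominant equivariant map. So Lemma 3 applies.

Identify $\bar{\mathsf N}=\mathsf N/\iota\mathsf A$ linearly with $\mathsf A\oplus\mathbb R^n$, so that $\ell$ is the first projection. By property 2, $\mathcal W$ acts on $\bar{\mathsf N}$. For $\lambda$ in the closed dominant chamber put
$$\Psi(w\lambda,x)=w\cdot(\lambda,x).$$
The stabilizer of $\lambda$ is generated by simple reflections, so $\Psi$ is well defined by property 3. By property 1, it is an equivariant PL homeomorphism from the linear representation $\mathsf A\oplus\mathbb R^n$ to $\bar{\mathsf N}$.

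Let $\sigma_0$ be a linear section of $\mathsf N\to\bar{\mathsf N}$. By property 2, $\mathcal W$ maps fibres to fibres affinely. Hence
$$\sigma(\bar v)=\frac1{|\mathcal W|}\sum_ww\,\sigma_0(w^{-1}\bar v)$$
is an equivariant PL section. The required map is $(\lambda,\tau,x)\mapsto\sigma(\Psi(\lambda,x))+\iota\tau$. ∎

**Lemma 6.** *If $f\in\mathcal O(X)$ satisfies $v(f)\ge0$ for all $v\in\mathrm{Sk}(\Omega)$, then $f$ is constant.*

*Proof.* By (S3) we may assume $X=X_\zeta\times(Z^0)^{2g}$. By Lemma 2, $\pi^*f=P/\prod_e\delta(t_{e^+})^m$ for a Laurent polynomial $P$. The hypothesis says that the Newton polytope of $P$ lies in that of the denominator. So $P$ involves only characters of $T^{\mathsf E}$. Hence $f$ is the pullback of a rational function $\varphi$ under the morphism $X\to(T/W)^{\mathsf E}$.

The image of this morphism contains every point at which at most one $t_{e^+}$ is singular. Indeed, each pair of pants then has at most one singular $t_j$, and by cyclic symmetry we may take $j=1$. Choose $a$ so that $u(a)t_1^{-1}$ is a regular element of $H$, and choose $a'$ to solve (5). Then (4) gives a triple of regular elements with the prescribed images in $T/W$. Regular elements with the same image in $T/W$ are conjugate [St], so these triples can be glued.

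The image thus contains a general point of every divisor, so $\varphi$ has no poles. Then $\pi^*f$ is a Laurent polynomial whose Newton polytope lies in $\{0\}$. ∎

## 4. Proofs of (a) and (b)

**Proof of (a).** Embed $X$ in a normal projective variety as the complement of an effective ample Cartier divisor. Take a log resolution $Y$ that carries a relatively ample exceptional divisor. Let $D_Y$ be the reduced preimage of the boundary, and let $E_Y$ be the sum of the other exceptional divisors. There is an ample divisor $A$ supported on $D_Y+E_Y$ with positive coefficients along $D_Y$. Put
$$\Theta=D_Y+\tfrac12E_Y,\qquad R=\mathrm{div}\,\Omega+\Theta\sim_{\mathbb Q}K_Y+\Theta .$$
Since $\Omega$ is logarithmic and $X$ is canonical, $R$ is effective and its support contains $E_Y$.

For any divisor $F$ over $Y$, the number $a_\Omega(F)$ is the sum of $\mathrm{ord}_FR$ and the log discrepancy of $(Y,\Theta)$ along $F$. Both terms are nonnegative, so $a_\Omega(F)=0$ forces $\mathrm{ord}_FR=0$. Sections of multiples of $R$ therefore satisfy the hypothesis of Lemma 6. So $R$ has Iitaka dimension zero.

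Writing $\Theta=(\Theta-\epsilon A)+\epsilon A$ shows that $\Theta$ is $\mathbb Q$-linearly equivalent to a big klt boundary. By [BCHM, Corollaries 1.4.2 and 3.9.2], the $(K_Y+\Theta)$-MMP with scaling of $A$ ends with a model $Y'$ on which the transform $R'$ is semiample. Hence $R'=0$, and the contracted divisors are exactly the components of $R$. The pair $(Y',D_{Y'})$ is dlt, and $\mathrm{div}\,\Omega=-D_{Y'}$.

The transform $A'$ is big and effective, with support $D_{Y'}$. It is nef, because $R'+\lambda A'$ is nef for the last scaling number $\lambda>0$. By the base point free theorem, it defines a birational morphism $\mu:Y'\to\bar X$ onto a normal projective variety.

Put $D=\mu_*D_{Y'}$. Then $K_{\bar X}+D\sim0$ and $\mu$ is crepant. The variety $\bar X\setminus D$ is affine, with coordinate ring $\mathcal O(Y'\setminus D_{Y'})$. This ring is $\mathcal O(X)$, because $Y'\setminus D_{Y'}$ and $X$ are normal and isomorphic in codimension one. So $\bar X\setminus D=X$.

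Let $Y^\circ$ be the open subset of $Y$ untouched by the MMP. It contains the generic point of every lc centre of $(Y',D_{Y'})$, since discrepancies strictly increase over its complement. Sections of multiples of $A$ give sections of multiples of $A'$, so $\mu$ is injective on $Y^\circ$. By Zariski's main theorem it is an open immersion there. Thus $(\bar X,D)$ is lc, and it is snc at the generic point of each lc centre. So it is dlt. ∎

**Proof of (b).** Let $(\bar X,D)$ be any dlt log Calabi–Yau compactification. Then $\mathrm{div}(f\Omega^m)=-mD$ for some $m>0$ and some unit $f$ on $X$. Log canonicity gives $\mathrm{ord}_Ff\ge0$ whenever $a_\Omega(F)=0$. By Lemma 6, $f$ is constant, so $\mathrm{div}\,\Omega=-D$.

By (S2) and (S3), restriction of valuations is a surjection $\mathsf N\to\mathrm{Cone}\,\mathcal D(D)$ whose fibres are the $\mathcal W$-orbits. We check that it is PL.

Given a stratum, choose an affine neighbourhood $\mathrm{Spec}\,\mathbb C[f_1,\dots,f_k]$ of its generic point that meets only the strata containing it. The preimage of its cone is $\{v:v(f_j)\ge0\ \forall j\}$. By (S1), this is a finite union of polyhedral cones, and the coordinates $v(z_i)$ are PL on it.

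By Proposition 5, $\mathrm{Cone}\,\mathcal D(D)$ is therefore PL homeomorphic to $(\mathsf A\oplus\mathsf A\oplus\mathbb R^n)/\mathcal W$, which is the space in the statement.

Lange [La] proved that if a finite subgroup of $O(d)$ is generated by elements whose fixed spaces have codimension two, then the quotient of $\mathbb R^d$ is PL homeomorphic to $\mathbb R^d$. The reflections of $\mathcal W$ act in this way. So $\mathcal D(D)$ is the link of a point in a PL $d$-manifold, and hence a PL $(d-1)$-sphere. ∎

## 5. The Hitchin map along algebraic curves

Fix a closed embedding of $X$ in an affine space and put $\psi(x)=\log(3+\|x\|^2)$. Let $\theta$ be the Higgs field of $x$. Let $\mathcal E(x)=\|\theta\|^2_{L^2}$ be its energy, computed with the harmonic metric.

The $L^2$ metric on $X^{\rm good}$ is hyperkähler. Up to a positive constant, $\mathcal E$ is a Kähler potential for it in the complex structure of $X$ ([Hi1, §9], [HKLR, §3]). Below, $C$ denotes positive constants independent of $x$.

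**Lemma 7.** *We have $\mathcal E\le C\psi^2$. Outside a compact set, every tangent vector $\xi$ to $X^{\rm good}$ satisfies*
$$|d\hat h(\xi)|\le C\,\|\xi\|_{L^2}/\psi .$$

*Proof.* A finite morphism changes $\psi$ by a bounded factor. So we may assume $z=1$, and we embed $G\subset SL_n$. We claim that
$$\psi\le C(1+\sup|\theta|),\qquad\sup|\theta|\le C(1+|h|),\qquad|h|^2\le C\mathcal E,\qquad\mathcal E\le C\psi^2.\tag{7}$$

For the first inequality, the flat connection is a unitary connection plus $\theta+\theta^*$. In a unitary frame, the monodromies of fixed generators therefore have norm at most $e^{C\sup|\theta|}$.

The second is Simpson's estimate (cf. [Si1, Lemma 2.7]). Let $\lambda_j$ be the eigenvalues of $\theta$, which are $O(|h|)$. At a maximum of $|\theta|$, combine the standard inequalities
$$\Delta\log|\theta|^2\ge C^{-1}\frac{|[\theta,\theta^*]|^2}{|\theta|^2}-C,\qquad|[\theta,\theta^*]|\ge C^{-1}\Big(|\theta|^2-\sum|\lambda_j|^2\Big).$$
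They give $|\theta|^2\le\sum|\lambda_j|^2+C|\theta|$ there.

The third follows by homogeneity from $\int_\Sigma|h_i|^{2/m_i}\le C\mathcal E$, where the $h_i$ are the components of $h$.

For the fourth, represent $x$ by a vector $w\in\mathrm{End}(\mathbb C^n)^{2g}$ of minimal norm in its closed orbit. Let $P_j$ be homogeneous generators of the $G$-invariants. By Kempf–Ness theory, the minimal vectors form a closed cone on which the $P_j$ have no common zero except $0$. Hence $\|w\|\le C\max_j|P_j(w)|^{1/\deg P_j}$.

So the generators of $\pi_1\Sigma$ move the base point of the symmetric space of $G$ by at most $C\psi$. Geodesic coning over a fixed triangulation of $\Sigma$ gives an equivariant map with Lipschitz constant at most $C\psi$. The harmonic map minimizes energy, and this proves (7).

In particular, $|h|$ is comparable to $\psi$ outside a compact set. Represent $\xi$ by a harmonic pair $(\dot A,\dot\theta)$. Then
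$$\|dh_i(\xi)\|_{L^2}\le C\sup|\theta|^{m_i-1}\,\|\dot\theta\|_{L^2}\le C|h|^{m_i-1}\|\xi\|_{L^2}.$$
By homogeneity, $|d\hat h(\xi)|\le C\sum_i|h|^{-m_i}\|dh_i(\xi)\|_{L^2}$. The lemma follows. ∎

Let $\mathcal B^\diamond\subset\mathcal B$ be the set where the discriminant $\prod_\alpha\alpha(\theta)$ has only simple zeros. It is a Zariski open cone. It is nonempty by Bertini's theorem, since the bundles $K_\Sigma^{m_i}$ are globally generated. We recall a known fact.

**Lemma 8.** $h^{-1}(\mathcal B^\diamond)\subset X^{\rm good}$.

*Proof.* At a point that is not good, the $G^{\rm ad}$-Higgs bundle has a nontrivial semisimple automorphism. Split the adjoint bundle as $V_0\oplus V_1$, where $V_0$ is the fixed subalgebra and $V_1\ne0$ is its orthogonal complement. The subalgebra $V_0$ is reductive of maximal rank and contains $\theta$.

The discriminant is that of $V_0$ multiplied by $\det(\mathrm{ad}\,\theta|_{V_1})$. This last factor is a section of a positive power of $K_\Sigma$, so it vanishes somewhere. Locally it is the square of a Pfaffian, so the zero is not simple. ∎

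Choose a smooth degree one map $\mathbb S\to\mathbb S$ that collapses the complement of a small closed ball in $\mathbb S\cap\mathcal B^\diamond$ to a point $*$. From now on, $f$ denotes its composite with $\hat h$. Outside a compact set, $f$ is homotopic to $\hat h$, equals $*$ near $X\setminus X^{\rm good}$, and satisfies the estimate of Lemma 7.

**Lemma 9.** *For all large $R$ and every irreducible algebraic curve $\Gamma\subset X$, the Dirichlet energy satisfies*
$$\int_{\Gamma\cap\{\psi\ge R\}}|df|^2\le\frac{C\deg\Gamma}{R}.$$

*Proof.* We may assume that $\Gamma$ meets $X^{\rm good}$, and we work on its normalization. There $\mathcal E$ is locally bounded, and subharmonic off a finite set. So it extends subharmonically.

We have $dd^c\psi\ge0$ and $\int_\Gamma dd^c\psi\le C\deg\Gamma$. By Stokes' theorem,
$$\int_{\psi\le2R}d\psi\wedge d^c\psi=\int_0^{2R}\Big(\int_{\psi\le t}dd^c\psi\Big)dt\le CR\deg\Gamma .$$
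Let $\kappa\ge0$ be a smooth function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Integrating by parts and using $0\le\mathcal E\le C\psi^2$, we get
$$\int_{\psi\le R}dd^c\mathcal E\le\int\mathcal E\,dd^c\kappa(\psi/R)\le CR^2\int_{\psi\le2R}\Big(\frac{dd^c\psi}{R}+\frac{d\psi\wedge d^c\psi}{R^2}\Big)\le CR\deg\Gamma .$$
Since $\mathcal E$ is a Kähler potential, this bounds the area of $\Gamma\cap\{\psi\le R\}$ in the $L^2$ metric. By Lemma 7, the energy of $f$ on $\{2^jR\le\psi\le2^{j+1}R\}$ is at most $C\deg\Gamma/(2^jR)$. Now sum over $j\ge0$. ∎

## 6. Factoring through the dual complex

Fix a dlt log Calabi–Yau compactification $(\bar X,D)$. Take a projective log resolution $p:Y\to\bar X$ that is an isomorphism over the snc locus and for which $p^{-1}(D)$ is a divisor [Ko, Theorem 10.45]. Let $\Delta=\sum\Delta_i$ be the union of $p^{-1}(D)$ and the exceptional divisors. Then $Y\setminus\Delta=X^{\rm reg}$.

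Put $\mathcal K=\mathcal D(\Delta)$. Let $\mathcal K'$ be the subcomplex spanned by the components that do not lie over $D$.

Let $\sigma_i$ be the canonical section of $\mathcal O(\Delta_i)$, and put $L_i=\max(0,-\log\|\sigma_i\|)$. Scale the Hermitian norms so that $L_i$ is supported in a thin neighbourhood of $\Delta_i$. As in the definition of $\mathrm{ev}$, these functions give a map
$$L:X^{\rm reg}\to\mathrm{Cone}\,\mathcal K .$$
Write $[L]$ for the induced map to $\mathcal K$.

Let $s$ be the sum of the coordinates belonging to components over $D$, and let $s'$ be the sum of the others. We regard both as functions on the cone and on $X^{\rm reg}$. A sequence leaves every compact subset of $X$ exactly when $s\to\infty$.

Call a map or homotopy on $\{s\ge s_0\}$ *admissible* if, for each $R$, it equals $*$ wherever $s\le R$ and $s'$ is large enough. An admissible map or homotopy on $X^{\rm reg}$ extends continuously by $*$ to the complement of a compact set in $X$. The map $f$ is admissible.

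**Proposition 10.** *Near infinity, $f$ is admissibly homotopic to $\phi_Y\circ[L]$ for some map $\phi_Y:(\mathcal K,\mathcal K')\to(\mathbb S,*)$.*

*Proof.* A Hermitian metric on $T_Y(-\log\Delta)$ gives a complete Riemannian metric on $X^{\rm reg}$. Give the cone its piecewise Euclidean path metric. Then $L$ is Lipschitz. We construct homotopies in $\mathbb R^d\setminus0$ and project them to $\mathbb S$.

*Step 1: small mean oscillation.* Cover $Y$ by finitely many coordinate polydiscs with three properties: the coordinates $z_j$ are rational functions, they extend to coordinates on a larger polydisc, and $\Delta=\{z_1\cdots z_k=0\}$ there. In such a chart the metric is comparable to
$$\sum_{j\le k}|dz_j/z_j|^2+\sum_{j>k}|dz_j|^2 .$$
Let $P(x,t)$ be the polydisc about $x$ with radii $t|z_j(x)|$ for $j\le k$ and $t$ for $j>k$. There is $t_0>0$ such that, for $t\le2t_0$,
$$P(x,t/C)\subset B(x,t)\subset P(x,Ct).$$
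On these sets the normalized Riemannian and Lebesgue measures are uniformly comparable.

The discs in $P(x,Ct)$ parallel to a coordinate axis lie on algebraic curves from finitely many algebraic families. These curves have bounded degree. By Lemma 9, the energy of $f$ on the discs tends to zero uniformly as $s(x)\to\infty$.

The Poincaré inequality bounds the variance on a disc by a constant times the energy, with a constant independent of the radius. On a product, the variance is at most the sum of the averaged variances in the separate factors. Hence, uniformly for $0<t\le2t_0$,
$$\frac1{\mathrm{vol}(B(x,t))^2}\iint_{B(x,t)^2}|f(y)-f(y')|^2\,dy\,dy'\longrightarrow0\quad\text{as }s(x)\to\infty.\tag{8}$$

*Step 2: averaging.* Let $\mu_{x,t}$ be the probability measure with density proportional to $\max(0,t-\mathrm{dist}(x,\cdot))$. Put $f_t(x)=\int f\,d\mu_{x,t}$ and $f_0=f$. This is continuous in $(x,t)$, and admissible because $L$ is Lipschitz. By (8),
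$$1-|f_t(x)|^2=\tfrac12\iint|f(y)-f(y')|^2\,d\mu_{x,t}(y)\,d\mu_{x,t}(y')\longrightarrow0$$
uniformly in $t\le t_0$. So near infinity $f$ is admissibly homotopic to $\bar f=f_{t_0}$.

If $\mathrm{dist}(x,x')\le t_0$, then (8) applied to $B(x,2t_0)$ shows that $\bar f(x)-\bar f(x')\to0$ as $s(x)\to\infty$. By chaining along geodesics, the same holds whenever $\mathrm{dist}(x,x')$ stays bounded.

*Step 3: if $\mathrm{dist}(L(x),L(x'))$ is bounded, so is $\mathrm{dist}(x,x')$.* By compactness it suffices to consider sequences $x_n\to y$ and $x_n'\to y'$ in $Y$. The coordinates of $L(x_n)$ that tend to infinity single out the cone of the open stratum containing $y$. So $y$ and $y'$ lie in the same open stratum, which is connected.

Join them by a path in this stratum, and cover the path by finitely many charts. In each chart, move the coordinates $z_j$ with $j>k$ and keep the others fixed. This moves $x_n$ a bounded distance, to points $x_n''\to y'$.

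The distance from $L(x_n'')$ to $L(x_n')$ is still bounded. So in a chart at $y'$, the numbers $\log|z_j(x''_n)/z_j(x'_n)|$ are bounded for $j\le k$. Hence $\mathrm{dist}(x_n'',x_n')$ is bounded.

*Step 4: descent to the cone.* Local coordinates at a point of each open stratum show that every point of the cone is within a uniform distance of the image of $L$. Choose a locally finite partition of unity $\{\kappa_j\}$ on the cone, with supports of diameter at most one. Choose points $x_j$ with $L(x_j)$ at uniformly bounded distance from $\mathrm{supp}\,\kappa_j$.

For $s$ large put $\Phi=\sum_j\kappa_j\,\bar f(x_j)$. This map is admissible. By Steps 2 and 3, $|\Phi|\to1$ and $\Phi\circ L-\bar f\to0$ as $s\to\infty$. So for large $s_0$, linear interpolation is an admissible homotopy from $\bar f$ to $\Phi\circ L$ on $\{s\ge s_0\}$.

Finally, slide radially in the cone to the level $\{s=s_0\}\cong\mathcal K\setminus\mathcal K'$. This is again an admissible homotopy. The restriction of $\Phi/|\Phi|$ to this level extends by $*$ to the required map $\phi_Y$. ∎

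The next lemma lets us pass from $\mathcal K$ to $\mathcal D(D)$ without discarding the singular locus. Its proof adapts the method of de Fernex–Kollár–Xu [dFKX].

**Lemma 11.** *The group $H^{d-1}(\mathcal K,\mathcal K';\mathbb Z)$ is generated by the class dual to the simplex of any one zero-dimensional stratum of $D$.*

*Proof.* The group has a generator $[q]$ for each point stratum $q$ of $\Delta$ in $p^{-1}(D)$. It has a relation $\sum_{q\in\Gamma}\pm[q]=0$ for each curve stratum $\Gamma\subset p^{-1}(D)$.

Since $(\bar X,D)$ is dlt, $K_Y+\Delta-p^*(K_{\bar X}+D)$ is effective and its support is the whole exceptional locus. By [Bi, Theorem 1.8], a $(K_Y+\Delta)$-MMP over $\bar X$ with ample scaling terminates and contracts all these divisors. Each intermediate pair is $\mathbb Q$-factorial and dlt, and its strata are birational transforms of strata of $\Delta$. We keep the name $\Delta$ for its boundary.

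*Claim. If a point stratum $q$ lies in the exceptional locus of one of the extremal contractions $\mu$, then $\mu$ contracts a curve stratum through $q$.*

Let $Z$ be a minimal stratum, possibly the whole space, that contains a contracted curve through $q$. Suppose $\dim Z\ge2$. Choose two components $\Delta_1,\Delta_2$ through $q$ that do not contain $Z$.

By minimality, neither contains a contracted curve of $Z$ through $q$. Both are Cartier at $q$, so each has degree at least one on every such curve. For the same reasons, the fibre of $\mu|_Z$ has dimension one at $q$.

Remove $\Delta_1+\Delta_2$ from the boundary, and slightly lower the coefficients of the other components not containing $Z$. Adjunction gives a klt pair $(Z,\Theta)$. The divisor $-(K_Z+\Theta)$ is $\mu$-ample, and it has degree greater than $2$ on every contracted curve through $q$.

By Kawamata's theorem [Ka], each component $Z'$ of the locus of contracted curves in $Z$ is covered by contracted curves of degree at most $2(\dim Z'-\dim\mu(Z'))$. For a component through $q$, this bound is $2$. This contradiction proves the claim.

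Now let $q$ be as in the claim and lie over $D$, and let $\Gamma$ be the contracted curve stratum. Then $\Gamma$ lies over $D$ too. By adjunction,
$$0>(K+\Delta)\cdot\Gamma\ge-2+\#\{\text{point strata on }\Gamma\}.$$
So $q$ is the only point stratum on $\Gamma$ at this stage. Any other point stratum on the corresponding curve in $Y$ lay in an earlier exceptional locus. By induction on the steps, the relation given by $\Gamma$ shows that $[q]=0$.

A point stratum that never meets an exceptional locus lies on no $p$-exceptional divisor, so it is a stratum of $D$. The curve strata of $D$ impose on these remaining generators the relations of $H^{d-1}(\mathcal D(D))$. By (b), they therefore all agree up to sign. ∎

Fix a point stratum $q$ of $D$. Let $\beta_q$ denote the map, on $\mathcal K$ or on $\mathcal D(D)$, that collapses everything outside the open simplex of $q$ to the base point of $S^{d-1}$. On $\mathcal D(D)$ it is a homotopy equivalence, by (b).

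Since $p$ is an isomorphism near $q$, we may take the neighbourhoods defining $\mathrm{ev}$ to be thin and the $\lambda_i$ to equal the $L_i$ near $q$. Then $\beta_q\circ[L]=\beta_q\circ\mathrm{ev}$.

As $\dim\mathcal K=d-1$, Hopf's theorem classifies maps $(\mathcal K,\mathcal K')\to(\mathbb S,*)$ up to homotopy by $H^{d-1}(\mathcal K,\mathcal K')$. By Lemma 11, $\phi_Y$ is homotopic rel $\mathcal K'$ to $\gamma\circ\beta_q$ for a based map $\gamma:S^{d-1}\to\mathbb S$. Composed with $[L]$, this homotopy extends continuously by $*$ over $X^{\rm sing}$. Together with Proposition 10, this gives
$$f\simeq\gamma\circ\beta_q\circ\mathrm{ev}\quad\text{near infinity in }X,\text{ by a homotopy equal to }*\text{ on }X^{\rm sing}.\tag{9}$$

## 7. The degree: proof of (c)

It remains to show that $k=\deg\gamma$ is $\pm1$. Then $\gamma\circ\beta_q$ is a homotopy equivalence of spheres, so it is homotopic to a homeomorphism $\phi$, and (9) proves (c).

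**The case $\zeta=1$.** The Hitchin section for $H$ [Hi2], together with the obvious section for $Z^0$, gives a continuous section of $h$. Restricting it to a large sphere gives a map $j:\mathbb S\to X$, with image near infinity, such that $\hat h\circ j=\mathrm{id}$. By (9),
$$k\cdot\deg(\beta_q\circ\mathrm{ev}\circ j)=1,$$
so $k=\pm1$.

**The general case.** We fix $G$ and show, by comparing periods of $\Omega$, that $|k|$ is independent of $\zeta$ in (1).

Consider a map to a $(d-1)$-sphere that is defined near infinity and sends $X^{\rm sing}$ to the base point. Pulling back the fundamental class and taking the coboundary gives a homotopy invariant in
$$H^d_c(X,X^{\rm sing})=H^d_c(X^{\rm reg})\cong H_d(X^{\rm reg}).$$
It is represented by the preimage of a regular value, cut by a high level set of an exhaustion function.

For $f$, this is the class of a Hitchin fibre $F$ over a point of $\mathcal B^\diamond$. For $\beta_q\circ\mathrm{ev}$, it is the class of a small torus $T_q=\{|z_1|=\dots=|z_d|=\epsilon\}$ at $q$. So (9) gives
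$$\int_F\Omega=\pm k\int_{T_q}\Omega=\pm k\,(2\pi i)^d\,\mathrm{Res}_q\Omega .\tag{10}$$

*The residue.* Choose $v\in\mathsf N$ with rationally independent coordinates and trivial stabilizer in $\mathcal W$. Its restriction to $\mathbb C(X)$ has rational rank $d$, so it lies in the interior of the cone of a point stratum. Take this stratum as $q$.

The decomposition group of $v$ is trivial, so $v$ and its restriction have the same value group. Hence the $v$-leading monomials of $\pi^*z_1,\dots,\pi^*z_d$ form a basis of the characters of $\mathbb T$. Comparing leading terms in Proposition 4 gives $\mathrm{Res}_q\Omega=\pm c$. Its absolute value is nonzero and independent of $\zeta$.

*The fibre period.* By (1) it suffices to treat $X=X_\zeta$. Let $\omega$ be the Goldman form associated with the Killing form. Witten identified Reidemeister torsion with symplectic volume [Wi, §4]. This gives $\Omega=\pm c_0\,\omega^{d/2}$, where $c_0$ depends only on the normalization of the Haar forms and not on $\zeta$. The identity is proved on the unitary locus, which is Zariski dense.

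By Chern–Weil theory, $[\omega]$ is a fixed multiple of $\int_\Sigma\mathrm{ch}_2(\mathrm{ad})$, where $\mathrm{ad}$ is the universal adjoint bundle.

The fibre $F$ covers, with degree $|Z(H)|^{2g}$, the Hitchin fibre $\bar F_\zeta$ in the component of the $G^{\rm ad}$-moduli space indexed by $\zeta$. Let $\tilde\Sigma\to\Sigma$ be the cameral cover, which is smooth and connected. We use the following facts from abelianization [DG, DP].

- The $\bar F_\zeta$ are the connected components of a single torsor under a commutative algebraic group $\mathcal P$.
- Pulled back to $\tilde\Sigma$, the universal bundle has a canonical Borel reduction. Let $\mathcal L$ be the associated $T^{\rm ad}$-bundle.
- Translation by an element of $\mathcal P$ tensors $\mathcal L$ with a $W$-equivariant $T^{\rm ad}$-bundle on $\tilde\Sigma$.

The degree of a $W$-equivariant bundle is a $W$-invariant cocharacter of $T^{\rm ad}$, and hence is zero. The pullback of $\mathrm{ch}_2(\mathrm{ad})$ equals $\frac12\sum_\alpha c_1(\alpha(\mathcal L))^2$, so it is invariant under $\mathcal P$. Therefore $[\omega]$ is invariant too, and $\int_{\bar F_\zeta}\omega^{d/2}$ is independent of $\zeta$.

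By (10), $|k|$ is independent of $\zeta$. It equals $1$ for $\zeta=1$, so it always equals $1$. This proves (c). ∎
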